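\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\vv}{\mathbf{v}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Projective Szemer\'edi theorem in finite fields]{Projective Szemer\'edi theorem in finite fields and mixing on flag varieties}
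\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subset of $\PP^n(\FF_q)$ with no projective image of a given configuration of $k+1$ points has $O(q^{n-c})$ elements, where $c>0$ depends only on $k$. More generally, take a simple algebraic group of bounded rank over a finite field of odd order, and any fixed number of parabolic subgroups, every two of which generate the group. We prove that functions invariant under these subgroups are asymptotically independent, with a power saving. We also obtain a sparse counting lemma, valid for all configurations, in arbitrary subgraphs of the incidence graph of the projective plane. The proofs use dilation invariance to lower the degree of Gowers norms along a root subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Our first result is a polynomial bound in the form of Szemer\'edi's theorem that allows a configuration to be moved by projective transformations.

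\begin{theorem}\label{bounds}
For every $k\geq1$ there are $c,C>0$ with the following property. Let $n\geq 1$, let $q$ be a prime power, and let $a_0,\dots,a_k\in\PP^n(\FF_q)$ be distinct. Then every $A\subseteq\PP^n(\FF_q)$ with $|A|\geq Cq^{n-c}$ contains $ga_0,\dots,ga_k$ for some $g\in\PGL_{n+1}(\FF_q)$.
\end{theorem}

For instance, if $p>k$ is prime, then any $Cp^{1-c}$ elements of $\FF_p$ include a M\"obius image of $\infty,1,\dots,k$, that is, a configuration
\[
x,\quad x+\frac{\lambda}{y+1},\quad\dots,\quad x+\frac{\lambda}{y+k}\qquad(\lambda\neq0).
\]
No power saving is possible for affine images, even of three points, by Behrend's construction \cite{Beh}.

We deduce Theorem \ref{bounds} from an asymptotic formula.

\begin{theorem}\label{count}
Let $a_0,\dots,a_k\in\PP^n(\FF_q)$ be distinct and $f_0,\dots,f_k:\PP^n(\FF_q)\to\CC$ be $1$-bounded. Then
\[
\EE_{g\in\GL_{n+1}(\FF_q)}\prod_{i=0}^k f_i(ga_i)=\prod_{i=0}^k\EE f_i+O_k\big(q^{-2^{-2^k}}\big).
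\]
\end{theorem}

Thus a random projective image of an arbitrary set looks locally like a random set, although the group is at most $3$-transitive. Our main theorem extends this to all flag varieties. By a \emph{simple} group we mean a connected semisimple group whose root system over $\overline{\FF}_q$ is irreducible. It need not be split.

\begin{theorem}\label{main}
Let $k,r\geq1$. There is $c=c(k,r)>0$ such that the following holds. Let $q$ be odd, and let $\GG$ be a simple algebraic group over $\FF_q$ of absolute rank at most $r$. Let $\mathbf P_0,\dots,\mathbf P_k$ be parabolic $\FF_q$-subgroups, any two of which generate $\GG$. If $f_i:\GG(\FF_q)\to\CC$ is $1$-bounded and right-invariant under $\mathbf P_i(\FF_q)$ for each $i$, then
\[
\EE_{g\in\GG(\FF_q)}\prod_{i=0}^k f_i(g)=\prod_{i=0}^k\EE f_i+O_{k,r}(q^{-c}).
\]
\end{theorem}

The hypothesis is necessary: if $\mathbf P_i$ and $\mathbf P_j$ lie in a common proper parabolic subgroup, then we can take $f_i=f_j$. It is satisfied by any family of distinct maximal parabolic $\FF_q$-subgroups. For example, sets of points and lines of density $Cq^{-c}$ in $\PP^2(\FF_q)$ contain a projective copy of every bounded point--line configuration that occurs in this plane. The same goes for subspaces of projective and polar spaces of bounded dimension.

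In the plane we can also restrict the incidences themselves. Let $\Fl$ be the set of flags $(p,\ell)$, with $p\in\ell$, in $\PP^2(\FF_q)$. These are the edges of the incidence graph. For $f:\Fl\to\CC$, put
\[
\|f\|_\square=\sup_{u,w}\Big|\EE_{(p,\ell)\in\Fl}f(p,\ell)u(p)w(\ell)\Big|,
\]
where $u,w$ range over $1$-bounded functions.

\begin{theorem}\label{flags}
For every $k$ there is $c>0$ such that for all prime powers $q$, all distinct $\tau_0,\dots,\tau_k\in\Fl$ and all $1$-bounded $f_0,\dots,f_k:\Fl\to\CC$,
\[
\Big|\EE_{g\in\GL_3(\FF_q)}\prod_{i=0}^kf_i(g\tau_i)\Big|\ll_k\|f_0\|_\square^c+q^{-c}.
\]
\end{theorem}

Let $\kappa$ be a $[0,1]$-valued function on all pairs (point, line). We call $\kappa$ a \emph{$\delta$-model} of $\Ed\subseteq\Fl$ if $|\Ed\cap(X\times Y)|/|\Fl|$ is within $\delta$ of $\EE_{p,\ell}\kappa(p,\ell)1_X(p)1_Y(\ell)$ for all sets $X$ of points and $Y$ of lines. We write $t(J,\kappa)$ for the homomorphism density of a bipartite graph $J$ in $\kappa$.

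\begin{corollary}\label{counting lemma}
Given $k$ and $\varepsilon>0$, there are $\delta>0$ and $q_0$ such that the following holds for odd $q\geq q_0$. Let $J$ be a subgraph of the incidence graph with at most $k$ vertices, let $\Ed\subseteq\Fl$, and let $\rho$ be the proportion of $g\in\GL_3(\FF_q)$ that map all edges of $J$ into $\Ed$. Then $|\rho-t(J,\kappa)|\leq\varepsilon$ for every $\delta$-model $\kappa$ of $\Ed$, and $\rho\geq(|\Ed|/|\Fl|)^{k^2}-\varepsilon$.
\end{corollary}

Theorem \ref{count} also gives a de Finetti theorem.

\begin{corollary}\label{de finetti}
Let $K$ be an infinite algebraic extension of a finite field. Every $\PGL_{n+1}(K)$-invariant random subset of $\PP^n(K)$ is a mixture of i.i.d.\ random subsets.
\end{corollary}

All our estimates are uniform in the configuration, and no general position is assumed. The exponents are very small, and we make no attempt to optimise them. Theorem \ref{main} does not cover characteristic $2$ or the Suzuki and Ree groups.

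Previous work on large configurations over finite fields takes one of three forms. One may ask for a positive proportion of all congruence classes \cite{BHIPR,McD}. One may prescribe the configuration and let the dimension grow with it \cite{LMP}. Or one may find homothetic copies by a Szemer\'edi-type theorem \cite{FuK}, a route that cannot give a power saving. For the projective group, Rudnev \cite{Rud} bounded the number of distinct cross-ratios from below, and Warren and Wheeler \cite{WW} bounded the number of copies of a pattern from above. Four points of $\PP^1$ are within reach of Fourier analysis, because sending one of them to infinity leaves a single linear equation. For five or more points of $\PP^1$, we know of no earlier asymptotic formula or polynomial bound.

Counting lemmas in sparse pseudorandom graphs \cite{CFZ} require a spectral gap that grows stronger as the degrees of $J$ increase, and the projective plane meets this requirement only for very sparse $J$. Conlon, Fox, Sudakov and Zhao \cite{CFSZ} asked which graphs can be counted in $C_4$-free graphs, and observed that their methods seem not to reach $3$-regular graphs. Corollary \ref{counting lemma} treats all graphs when the host lies in the incidence graph of a Desarguesian plane of odd order, with counts normalised by the number of copies in that plane. It does not address other hosts. Corollary \ref{de finetti} may be compared with Tsankov's de Finetti theorem for groups without algebraicity \cite{Tsa}, a hypothesis that fails for $\PGL_{n+1}(K)$.

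We use the degree lowering strategy of Peluse \cite{Pel}, applied to Gowers norms along one direction as in Kuca \cite{Kuc}. Replacing a function by its dual is a device from \cite{PP}, called stashing in \cite{Man}. Proposition \ref{PET} is an instance of PET induction \cite{Ber,Lei}. Grimmelt and Ter\"av\"ainen \cite{GT} recently applied degree lowering to linear patterns with random coefficients, and Tao \cite{Tao} studied a mixing problem in $\SL_2(\FF_q)$ by passing to a Borel subgroup.

\subsection*{Notation}
We write $\FF=\FF_q$, and $\EE$ denotes the average over a finite set. A function is \emph{$1$-bounded} if its modulus is at most $1$. A function $\phi$ on an $\FF$-vector space is \emph{homogeneous} if $\phi(\lambda v)=\phi(v)$ for all $\lambda\in\FF^\times$. Complex conjugation is denoted by $\C$, and $|\epsilon|$ is the sum of the coordinates of $\epsilon\in\{0,1\}^m$. We put $\Delta_hf(y)=f(y)\overline{f(y+h)}$ and $\Delta_{h_1,\dots,h_s}=\Delta_{h_1}\cdots\Delta_{h_s}$.

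Algebraic groups are printed in bold, and their groups of $\FF$-points in italic, so that $G=\GG(\FF)$. Implied constants and the exponent $c>0$ may change from line to line. They may depend on $k$, $r$ and the integer parameters $m,s,M$ below, but never on $q$ or on the functions. We may therefore assume that $q$ is large.

\section{Gowers norms along a root subgroup}\label{s:norms}

Let $H_1,\dots,H_s$ be subgroups of a finite abelian group $Y$. The box seminorm of $f:Y\to\CC$ is defined by
\[
\|f\|_{H_1,\dots,H_s}^{2^s}=\EE_{y\in Y}\ \EE_{h_1\in H_1,\dots,h_s\in H_s}\Delta_{h_1,\dots,h_s}f(y).
\]
We write $\|f\|_{U^s(H)}$ if all the subgroups equal $H$, and $\|f\|_{U^s}$ if they all equal $Y$. We use the standard properties of these seminorms (see \cite{Hos}). They are translation invariant and symmetric in the subgroups, and they do not decrease when a subgroup is appended. Moreover $\|f\|_H$ is the $L^2$ norm of the average $\EE(f|H)$ of $f$ over cosets of $H$, and
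\begin{equation}\label{recursion}
\|f\|_{H_1,\dots,H_s}^{2^s}=\EE_{h_{j+1}\in H_{j+1},\dots,h_s\in H_s}\|\Delta_{h_{j+1},\dots,h_s}f\|_{H_1,\dots,H_j}^{2^j}.
\end{equation}

\begin{lemma}\label{gvn}
If $u_j$ is $1$-bounded and $H_j$-invariant for $1\le j\le s$, then $|\EE fu_1\cdots u_s|\leq\|f\|_{H_1,\dots,H_s}$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz along $H_s$, the square of the left side is at most
\[
\EE_{h\in H_s}\EE_y\Delta_hf(y)\prod_{j<s}\Delta_hu_j(y).
\]
Now use induction on $s$, H\"older's inequality and \eqref{recursion}.
\end{proof}

For the rest of this section, let $\GG$ and $\mathbf P_i$ be as in Theorem \ref{main}, and put $D=\dim\GG$. The structure theory we need is in \cite{Bor,Car}. By Lang's theorem, each parabolic $\FF$-subgroup contains a Borel $\FF$-subgroup, and all Borel $\FF$-subgroups are conjugate under $G$.

A connected linear group of dimension $e$ over $\FF$ has between $(q-1)^e$ and $(q+1)^e$ rational points. A variety of dimension $e$ and bounded complexity has $O(q^e)$ rational points (see \cite{Tao}). The subgroups, cells and product maps that we use have complexity bounded in terms of $r$, since over $\overline\FF$ they are conjugate to members of a finite list defined over $\mathbb Z$. Hence each dense open set occurring below contains all but a proportion $O(1/q)$ of the rational points.

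Fix a Borel $\FF$-subgroup $\mathbf B\leq\mathbf P_0$ and a maximal $\FF$-torus in it. Let $\theta$ be the highest root. It is fixed by all diagram automorphisms, so it is defined over $\FF$, as is the cocharacter $d(\lambda)=\theta^\vee(\lambda)^{-1}$. Let $\mathbf U$ and $\mathbf U^+$ be generated by the root subgroups on which $d$ has positive and negative weight respectively, and let $\mathbf L$ be the centraliser of $d$. Then $\mathbf U^+\leq\mathbf B$, and multiplication $\mathbf U\times\mathbf L\times\mathbf U^+\to\GG$ is an open immersion.

The weight of $d$ is $2$ on the root subgroup $\mathbf Z$ of $-\theta$, and $1$ on the other root subgroups of $\mathbf U$. Consequently $U=\mathfrak v\times\FF$ for an $\FF$-vector space $\mathfrak v$, possibly zero, with $Z=\{0\}\times\FF$ and
\begin{equation}\label{heis}
(v,t)(v',t')=(v+v',\,t+t'+[v,v']),\qquad d(\lambda)(v,t)d(\lambda)^{-1}=(\lambda v,\lambda^2t),
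\end{equation}
where $[\cdot,\cdot]$ is an alternating bilinear form. Indeed, over $\overline\FF$ Chevalley's commutator formula gives such a law with some bilinear form $\beta$. Since $q$ is odd, replacing $t$ by $t-\frac12\beta(v,v)$ makes the form alternating. The section $\{t=0\}$ then consists of the elements inverted by $d(-1)$. It is therefore defined over $\FF$, and the coordinates descend to $\FF$.

We scale $t$ so that the $\FF$-homomorphism $\iota:\SL_2\to\GG$ attached to $\theta$ sends $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ to $(0,t)$. It sends upper triangular matrices into $\mathbf B$. As $\theta$ involves every simple root, $\mathbf B$ and $\mathbf Z$ generate $\GG$. The Gowers norm of $f:G\to\CC$ along $Z$ is given by
\[
\|f\|_{U^s(Z)}^{2^s}=\EE_{g\in G}\big\|t\mapsto f(g(0,t))\big\|_{U^s}^{2^s}.
\]

For $H\leq G$, let $E_Hf(g)=\EE_{h\in H}f(gh)$. This is an orthogonal projection on $L^2(G)$. We need the following estimate for two such projections.

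\begin{lemma}\label{gap}
Let $\mathbf P$ be a parabolic $\FF$-subgroup, and let $\mathbf H$ be a parabolic $\FF$-subgroup or $\mathbf Z$. If $\mathbf P$ and $\mathbf H$ generate $\GG$, then $\|E_HE_P-E_G\|\ll q^{-1/(2D)}$.
\end{lemma}
\begin{proof}
The closures of the sets $(\mathbf P\mathbf H)^j\mathbf P$ are irreducible and increase with $j$. When two consecutive ones coincide, they are stable under $\mathbf P$ and $\mathbf H$, and so they equal $\GG$. Hence $(\mathbf P\mathbf H)^D\mathbf P$ is dense.

Let $w$ be the corresponding product of $2D+1$ independent uniform elements of $P$ and $H$. Take a Borel $\FF$-subgroup $\mathbf B'\leq \mathbf P$. With probability $1-O(1/q)$, the element $w$ lies in the open Bruhat cell of $\mathbf B'$. The rational points of this cell form one double coset of $B'$, of density $1-O(1/q)$. The law of $w$ is bi-invariant under $B'$, so it is within $O(1/q)$ of uniform in total variation.

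Thus $\|(E_PE_HE_P)^D-E_G\|\ll1/q$. The operator inside the norm is $(S^*S)^D$ for $S=E_HE_P-E_G$, which proves the lemma.
\end{proof}

\section{Outline of the argument}

For projective space, the points $ga_i$ are linear functions of the matrix $g$. The count is therefore controlled by a Gowers norm of a homogeneous function. We lower the degree of this norm to $1$ by showing that a product of translates of homogeneous functions has no large Fourier coefficient away from $0$.

A general group has no such linear structure. We use the fact that $f_0$ is invariant under $d(\lambda)$, whereas $d(\lambda)$ moves a generic point of a flag variety along a quadratic curve in $U$. PET induction in $U$ then gives control by $\|f_0\|_{U^s(Z)}$. The given configuration need not be generic, so we first replace the functions by their duals many times. This produces a larger configuration in which every other point is almost uniformly distributed relative to the first. The norm $U^s(Z)$ involves only the cosets of $\iota(\SL_2(\FF))$, where the case of $\PP^1$ applies.

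For flags in the plane, we first carry out the argument for $\PP^1$ on the line of $\tau_0$, treating the flags on other lines as weights. This leaves two flags on that line. Their product is homogeneous in each of two variables, and a second degree lowering leads to the cut norm.

\section{Controlling the count by Gowers norms}\label{s:control}

We keep the notation of Section \ref{s:norms}. To a triple $\pi=(v,a,b)\in\mathfrak v\times\FF\times\FF$ we attach the curve
\[
\gamma_\pi(\lambda)=(\lambda v,\,a\lambda^2+b\lambda)\in U.
\]
The \emph{class} of $\pi$ is $(v,a)$. We call $\pi$ \emph{admissible} if $a\neq0$, or if its class is $(0,0)$ and $b\neq0$.

\begin{proposition}\label{PET}
For every $m$ there are $s\geq1$ and $c>0$ such that for any set $\Pi$ of at most $m$ admissible triples and any $1$-bounded $f,\Phi_\pi:G\to\CC$,
\[
\Big|\EE_{g\in G,\,\lambda\in\FF}f(g)\prod_{\pi\in\Pi}\Phi_\pi(g\gamma_\pi(\lambda))\Big|\ll\|f\|_{U^s(Z)}^c+q^{-c}.
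\]
\end{proposition}
\begin{proof}
Suppose first that all triples have class $(0,0)$. Replace $g$ by $g(0,t)$ and average over $t$. The factor indexed by $(0,0,b)$ is invariant when $(t,\lambda)$ is translated along $(-b,1)$, and $b\neq0$. Lemma \ref{gvn} and H\"older's inequality give the bound $\|f\|_{U^m(Z)}$.

Otherwise choose $\pi=(v,a,b)\in\Pi$ with $a\neq0$. Regard $f$ as the function $\Phi_0$ attached to the zero triple. Substitute $g\mapsto g\gamma_\pi(\lambda)^{-1}$, apply Cauchy--Schwarz in $g$ to remove $\Phi_\pi$, and undo the substitution. The square of our average is then at most
\[
\EE_{h\in\FF}\ \EE_{g,\lambda}\ \prod_{\pi'\in(\Pi\cup\{0\})\setminus\{\pi\}}\Phi_{\pi'}(g\gamma_{\pi'}(\lambda))\,
\overline{\Phi_{\pi'}\big(g\gamma_\pi(\lambda)\gamma_\pi(\lambda+h)^{-1}\gamma_{\pi'}(\lambda+h)\big)}.
\]
For $\pi'=(v',a',b')$, the group law \eqref{heis} gives
\[
\gamma_\pi(\lambda)\gamma_\pi(\lambda+h)^{-1}\gamma_{\pi'}(\lambda+h)=\gamma_{\pi'_h}(\lambda)\,u,\qquad
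\pi'_h=\big(v',\,a',\,b'+2h(a'-a-[v,v'])\big),
\]
where $u\in U$ does not depend on $\lambda$. We absorb $u$ into the function, and we multiply together functions attached to the same triple.

The triple $\pi'_h$ has the same class as $\pi'$. If that is the class of $\pi$, then $\pi'_h=\pi'$. If it is $(0,0)$, then the last entry of $\pi'_h$ is $b'-2ha$, which vanishes for only one $h$. So for all but $m+1$ values of $h$, the inner average has the original form, with the same $f$ and at most $2m+1$ admissible triples. No new class with nonzero second entry has appeared, and the class of $\pi$ has lost one member.

The proposition follows by a double induction, for all $m$ at once. The outer induction is on the number of classes with nonzero second entry. The inner one is on the size of one such class, from which $\pi$ is chosen until it is empty.
\end{proof}

Let $f_0,\dots,f_k$ be as in Theorem \ref{main}, and write $\Lambda(f_0,\dots,f_k)=\EE_g\prod_if_i(g)$. A \emph{replacement at $j$} changes $f_j$ to the dual function
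\begin{equation}\label{dual}
\overline{E_{P_j}\Big(\prod_{i\neq j}f_i\Big)},
\end{equation}
which is again $1$-bounded and right-invariant under $P_j$. A \emph{round} consists of replacements at $0,1,\dots,k$ in turn.

\begin{corollary}\label{control}
Let $f_0',\dots,f_k'$ be the functions obtained after $(D+1)^2$ rounds. There is $s=s(k,r)$ such that
\[
|\Lambda(f_0,\dots,f_k)|\ll\|f_0'\|_{U^s(Z)}^c+q^{-c}.
\]
\end{corollary}
\begin{proof}
After a replacement at $j$, the value of $\Lambda$ is $\|E_{P_j}\prod_{i\neq j}f_i\|_2^2$. By Cauchy--Schwarz, this is at least the squared modulus of the previous value. So it suffices to bound $\Lambda(f_0',\dots,f_k')$.

Expanding \eqref{dual} repeatedly, we find that
\[
\Lambda(f_0',\dots,f_k')=\EE_{w_1,\dots,w_m}\ \EE_gf_0'(g)\prod_{j=1}^m\phi_j(gw_j).
\]
Here $m=O(1)$, each $\phi_j$ is one of the original functions or its conjugate, and the outer average is with respect to some joint law. Each $w_j$ is a product of independent uniform elements of $P_{i_1},\dots,P_{i_t}$, in which consecutive indices are different. Every round increases the least such length by at least one, so $(D+1)^2\leq t=O(1)$.

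By Lemma \ref{gap},
\[
\|E_{P_{i_1}}\cdots E_{P_{i_t}}-E_G\|=\Big\|\prod_{e<t}(E_{P_{i_e}}E_{P_{i_{e+1}}}-E_G)\Big\|\ll q^{-(t-1)/(2D)}\leq q^{-D/2-1}.
\]
The total variation distance of $w_j$ from the uniform distribution is at most $|G|^{1/2}$ times this norm, and hence is $O(1/q)$.

Each $\phi_j$ is right-invariant under $x_jBx_j^{-1}$ for some fixed $x_j\in G$. So $\phi_j(g)=\psi_j(gx_j)$ with $\psi_j$ right-invariant under $B$. By the union bound, with probability $1-O(1/q)$ we have for all $j$
\[
w_jx_j=(v_j,a_j)\,l_j\,u_j^+,\qquad (v_j,a_j)\in U,\quad a_j\neq0,\quad l_j\in L,\quad u_j^+\in U^+.
\]
Fix such $w_1,\dots,w_m$. For $\lambda\neq0$, the element $d(\lambda)$ lies in $B$ and commutes with $l_j$. Replacing $g$ by $gd(\lambda)$ therefore gives
\[
\EE_gf_0'(g)\prod_j\phi_j(gw_j)=\EE_gf_0'(g)\prod_j\psi_j\big(g(\lambda v_j,\lambda^2a_j)l_j\big).
\]
Average over $\lambda$, include $\lambda=0$ at a cost of $O(1/q)$, and apply Proposition \ref{PET} to the triples $(v_j,a_j,0)$.
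\end{proof}

\section{Degree lowering}\label{s:lowering}

In this section $V$ is any finite-dimensional $\FF$-vector space. The parity of $q$ is unrestricted, except in Corollary \ref{root lowering}. An \emph{$m$-fold product} is a function
\[
\Phi(v)=\prod_{j=1}^m\phi_j(v+h_j)
\]
in which the $\phi_j$ are $1$-bounded and homogeneous. We call $h_1,\dots,h_m$ its \emph{shifts}.

\begin{proposition}\label{lowering}
If $\Phi$ is an $m$-fold product and $s\geq2$, then
\[
\|\Phi\|_{U^s}^{2^s}\leq|\EE\Phi|^2+O_{m,s}\big(q^{-2^{-2^{s-2}m}}\big).
\]
\end{proposition}

The proof uses a measure that depends only on the shifts. For $(\lambda,\mu)\in\FF\times\FF^m$ and $\epsilon\in\{0,1\}^m$, put $\lambda_\epsilon=\lambda+\epsilon\cdot\mu$. Let $\Omega$ be the set of $(\lambda,\mu)$ for which the $\lambda_\epsilon$ are distinct and nonzero. It has density $1-O_m(1/q)$. Let $\nu$ be the law on $V^{\{0,1\}^m}$ of
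\begin{equation}\label{nu}
z_\epsilon=\lambda_\epsilon^{-1}\Big(v-\sum_{j=1}^m\epsilon_j\mu_jh_j\Big),
\end{equation}
where $v\in V$ and $(\lambda,\mu)\in\Omega$ are independent and uniform.

\begin{lemma}\label{key}
Every nontrivial Fourier coefficient of $\nu$ is $O_m(1/q)$. For every $m$-fold product $\Phi$ with shifts $h_1,\dots,h_m$ and every $1$-bounded $u:V\to\CC$,
\[
\Big|\EE_v\Phi(v)u(v)\Big|^{2^m}\leq\operatorname{Re}\int\prod_\epsilon\C^{|\epsilon|}u(z_\epsilon)\,d\nu(\zz)+O_m(1/q).
\]
\end{lemma}
\begin{proof}
Fix a nontrivial additive character $\chi$ of $\FF$. A nontrivial character of $V^{\{0,1\}^m}$ has the form $\chi(\sum_\epsilon\xi_\epsilon(z_\epsilon))$, with $\xi_\epsilon\in V^*$ not all zero. Its average over $v$ in \eqref{nu} vanishes unless $\sum_\epsilon\xi_\epsilon/\lambda_\epsilon=0$. For fixed $\mu$, the left side of this equation is a rational function of $\lambda$ with distinct simple poles. It is nonzero, and it has fewer than $2^m$ zeros. This proves the first claim.

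For the second, homogeneity gives, for every $\lambda\neq0$,
\[
\EE_v\Phi(v)u(v)=\EE_vu(v/\lambda)\prod_j\phi_j(v+\lambda h_j).
\]
Put $\tilde u(v,\lambda)=u(v/\lambda)$ for $\lambda\neq0$, and $\tilde u(v,0)=0$. Average over $\lambda\in\FF$, at a cost of $O(1/q)$. On $V\times\FF$, the $j$-th factor is invariant under the line $H_j=\FF\cdot(-h_j,1)$. Lemma \ref{gvn} bounds the average by $\|\tilde u\|_{H_1,\dots,H_m}$. The $2^m$-th power of this seminorm equals the integral in the statement up to $O_m(1/q)$, the error coming from the complement of $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lowering}]
Taking $u$ to be a nontrivial character in Lemma \ref{key}, we see that all nontrivial Fourier coefficients of an $m$-fold product are $O_m(q^{-2^{-m}})$. For $\hh\in V^{s-2}$, the function $\Delta_\hh\Phi$ is a $2^{s-2}m$-fold product. By Parseval's identity,
\[
\|\Delta_\hh\Phi\|_{U^2}^4=\sum_\xi|\widehat{\Delta_\hh\Phi}(\xi)|^4\leq|\EE\Delta_\hh\Phi|^2+O_{m,s}\big(q^{-2^{-2^{s-2}m}}\big).
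\]
Averaging over $\hh$ bounds $\|\Phi\|_{U^s}^{2^s}$ by $\|\Phi\|_{U^{s-1}}^{2^{s-1}}$ plus the same error. Iterating down to $U^1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
By induction on $k$, it suffices to bound the left side when $\EE f_0=0$. Let $V=\FF^{n+1}$ and represent each $a_i$ by a vector. View the $f_i$ as homogeneous functions on $V$ that vanish at $0$. Singular matrices have density $O(1/q)$ uniformly in $n$, so we may average over $g\in\End(V)$.

For $1\leq j\leq k$, choose $\xi_j\in V^*$ with $\xi_j(a_j)=0$ and $\xi_j(a_0)=1$. The function $g\mapsto f_j(ga_j)$ is invariant under $H_j=\{h\otimes\xi_j:h\in V\}$. The seminorm of $g\mapsto f_0(ga_0)$ along $H_1,\dots,H_k$ is $\|f_0\|_{U^k}$. So Lemma \ref{gvn} bounds the average by $\|f_0\|_{U^k}$.

This norm is zero if $k=1$. If $k\geq2$, it is $O_k(q^{-2^{-2^{k-2}-k}})$ by Proposition \ref{lowering}, and $2^{k-2}+k\leq2^k$.
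\end{proof}

We return to the group $G$ of Section \ref{s:norms}.

\begin{corollary}\label{root lowering}
If $f:G\to\CC$ is $1$-bounded and right-invariant under $B$, then for every $s\geq1$,
\[
\|f\|_{U^s(Z)}^{2^s}\leq|\EE f|^2+O(q^{-c}).
\]
\end{corollary}
\begin{proof}
For each $g\in G$ there is a function $\phi_g$ on $\PP^1(\FF)$ with $f(g\iota(\sigma))=\phi_g(\sigma[1:0])$ for all $\sigma\in\SL_2(\FF)$. Then $f(g\iota(\sigma)(0,t))=\phi_g(\sigma[1:t])$, and so
\[
\|f\|_{U^s(Z)}^{2^s}=\EE_g\ \EE_{\mathbf t\in\FF^s}\ \EE_{\sigma\in\SL_2(\FF)}\prod_{\omega\in\{0,1\}^s}\C^{|\omega|}\phi_g(\sigma[1:\omega\cdot\mathbf t]).
\]
Multiplying $\sigma$ on the right by $\mathrm{diag}(1,a)$ only rescales $\mathbf t$. We may therefore let $\sigma$ range over $\GL_2(\FF)$.

For all but a proportion $O(1/q)$ of the $\mathbf t$, the points $[1:\omega\cdot\mathbf t]$ are distinct. Theorem \ref{count} then bounds the whole expression by
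\[
\EE_g|\EE\phi_g|^2+O(q^{-c})=\|E_Sf\|_2^2+O(q^{-c}),\qquad S=\iota(\SL_2(\FF)).
\]
Since $Z\leq S$, we have $\|E_Sf\|_2\leq\|E_Zf\|_2=\|E_ZE_Bf\|_2$. By Lemma \ref{gap}, this is at most $|\EE f|+O(q^{-c})$.
\end{proof}

\section{Configurations of flags in the plane}\label{s:flags}

In this section we prove Theorem \ref{flags}. Let $W=\FF^3$ and $G=\GL(W)$, and regard lines as two-dimensional subspaces of $W$. Let $V$ be the line of $\tau_0$. We embed $\GL(V)$ in $G$ by letting it act trivially on a complement of $V$. For $g\in G$ and $v\in V\setminus\{0\}$, put $\phi(g;v)=f_0(g[v],gV)$, and put $\phi(g;0)=0$. This function is homogeneous in $v$.

Let $\N_M$ be the convex hull of the functions $g\mapsto\prod_{j=1}^M\varphi_j(g\tau_j')$, where the $\varphi_j$ are $1$-bounded and the $\tau'_j$ are flags whose lines differ from $V$. This class is closed under complex conjugation, under multiplication by scalars of modulus at most $1$, and under right translation by $\GL(V)$. Also $\N_M\N_{M'}\subseteq\N_{M+M'}$. Define
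\[
\|\Psi\|_M=\max_{N\in\N_M}\Big|\EE_g\Psi(g)N(g)\Big|,\qquad
I_s(M)=\EE_{v\in V,\,\hh\in V^s}\|\Delta_\hh\phi(\cdot\,;v)\|_M,
\]
where the differences are taken in $v$. For any $1$-bounded $\Psi$ and any finite family $(\Phi_t)$ of functions on $G$,
\begin{equation}\label{vdc}
\Big(\EE_t\|\Psi\Phi_t\|_M\Big)^2\leq\EE_{t,t'}\|\Phi_t\overline{\Phi_{t'}}\|_{2M}.
\end{equation}
To see this, write $\|\Psi\Phi_t\|_M=\EE_g\Psi\Phi_tN_t$ with $N_t\in\N_M$, and apply Cauchy--Schwarz in $g$.

We need two lemmas. The first is a weighted form of Proposition \ref{lowering}.

\begin{lemma}\label{weighted}
For $s\geq2$ and $M\geq1$ there is $M'=M'(s,M)$ such that $I_s(M)\ll I_{s-1}(M')^c+q^{-c}$.
\end{lemma}

\begin{lemma}\label{slopes}
Let $K:W\times W\to\CC$ be $1$-bounded and homogeneous in each variable. Put $W_1=W\times\{0\}$ and $W_2=\{0\}\times W$. Let $H_j=\{(\alpha_jh,\beta_jh):h\in W\}$ with $(\alpha_j,\beta_j)\neq(0,0)$. Then
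\[
\|K\|_{H_1,\dots,H_M}\ll\|K\|_{W_1,W_2}^c+q^{-c}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{flags}]
Let $\Lambda$ be the average in question. Order the flags so that those with line $V$ are $\tau_i=([a_i],V)$ for $0\leq i\leq s$. After adding a flag with the function $1$ if necessary, we may assume that $s\geq1$. Define $\phi_i$ from $f_i$ as $\phi$ was defined from $f_0$, and let $b(g)=\prod_{i>s}f_i(g\tau_i)\in\N_k$. Then
\[
\Lambda=\EE_g\ \EE_{\sigma\in\End(V)}b(g\sigma)\phi(g;\sigma a_0)\prod_{i=1}^s\phi_i(g;\sigma a_i)+O(1/q),
\]
where $b(g\sigma)$ is taken to be $0$ for singular $\sigma$.

For each $g$, apply Lemma \ref{gvn} to the function $\sigma\mapsto b(g\sigma)\phi(g;\sigma a_0)$, using the subgroups from the proof of Theorem \ref{count}. For fixed values of $\sigma$ and the differences, the resulting product of $2^s$ copies of $b$ lies in $\N_{2^sk}$. H\"older's inequality gives $|\Lambda|^{2^s}\leq I_s(2^sk)+O(1/q)$. Iterating Lemma \ref{weighted}, we obtain
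\begin{equation}\label{toI1}
|\Lambda|\ll I_1(M)^c+q^{-c}
\end{equation}
for some $M=O(1)$.

A random pair in $V^2$ is a basis with probability $1-O(1/q)$. So there are a basis $v,v'$ of $V$, flags $\tau_j'$ with lines $\ell_j\neq V$, and $1$-bounded functions $\varphi_j$, such that
\[
I_1(M)\leq\Big|\EE_{g\in G}K(gv,gv')\prod_{j=1}^M\varphi_j(g\tau'_j)\Big|+O(1/q).
\]
Here
\[
K(x,y)=f_0([x],\langle x,y\rangle)\,\overline{f_0([y],\langle x,y\rangle)}
\]
for independent $x,y\in W$, and $K(x,y)=0$ otherwise. This function is homogeneous in each variable.

Extend the average to $g\in\End(W)$ at a cost of $O(1/q)$, setting $\varphi_j(g\tau_j')=0$ when $g$ is not injective on $\ell_j$. Let $\xi_j\in W^*$ have kernel $\ell_j$. The $j$-th factor depends only on $g|_{\ell_j}$, so it is invariant under $\{h\otimes\xi_j:h\in W\}$. Lemma \ref{gvn} now gives
\[
I_1(M)\leq\|K\|_{H_1,\dots,H_M}+O(1/q),\qquad H_j=\{(\xi_j(v)h,\xi_j(v')h):h\in W\}.
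\]
As $\ell_j\neq V$, the pair $(\xi_j(v),\xi_j(v'))$ is nonzero, and Lemma \ref{slopes} applies.

It remains to bound $\|K\|_{W_1,W_2}$. Fixing two of the four variables in its definition, we find $1$-bounded homogeneous functions $u,u'$ with
\[
\|K\|_{W_1,W_2}^4\leq\Big|\EE_{x,y}K(x,y)u(x)u'(y)\Big|.
\]
Up to an error $O(1/q)$, the last average equals
\[
\EE_\ell\Big(\EE_{p\in\ell}f_0(p,\ell)u(p)\Big)\Big(\EE_{p'\in\ell}\overline{f_0(p',\ell)}u'(p')\Big).
\]
The second bracket is a $1$-bounded function of $\ell$, so this has modulus at most $\|f_0\|_\square$. Together with \eqref{toI1}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weighted}]
Fix $\hh\in V^{s-2}$, and put $\Phi(g;v)=\Delta_\hh\phi(g;v)$ and $m=2^{s-2}$. For each $g$ this is an $m$-fold product, with shifts that do not depend on $g$. Let $\nu$ be the associated measure on $Y=V^{\{0,1\}^m}$. The quantity $I_s(M)$ is the average over $\hh$ of
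\[
\eta=\EE_{v,y,v'\in V}\big\|\Phi(\cdot\,;v)\overline{\Phi(\cdot\,;v+y)}\,R(\cdot\,;y,v')\big\|_M,
\]
where $R(g;y,v')=\overline{\Phi(g;v')}\Phi(g;v'+y)$. For suitable $N_{v,y,v'}\in\N_M$ we can write $\eta=\EE_g\EE_v\Phi(g;v)u_g(v)$ with
\[
u_g(v)=\EE_{y,v'}\overline{\Phi(g;v+y)}\,R(g;y,v')\,N_{v,y,v'}(g).
\]

Apply Lemma \ref{key} for each $g$, and expand the $2^m$ copies of $u_g$. The copies of $R$ do not involve $\zz$, and we bound them by $1$. This gives
\begin{equation}\label{eta}
\eta^{2^m}\leq\EE_g\|T_g\Psi_g\|_2+O(1/q),\qquad\Psi_g(\uu)=\prod_\epsilon\C^{|\epsilon|+1}\Phi(g;u_\epsilon).
\end{equation}
Here $T_g:L^2(Y)\to L^2(Y^2)$ is an operator of the form
\[
T_gF(\yy,\vv')=\int F(\yy+\zz)\,N_{\zz,\yy,\vv'}(g)\,d\nu(\zz),\qquad N_{\zz,\yy,\vv'}\in\N_{2^mM}.
\]

Put $e=2^m$. Since $\|\Psi_g\|_2\leq1$, the spectral theorem and H\"older's inequality give
\[
\|T_g\Psi_g\|_2^{2e}\leq\langle(T_g^*T_g)^e\Psi_g,\Psi_g\rangle.
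\]
Expand the right side and average over $g$. Each term contains a product of $2e$ weights, which lies in $\N_{M_1}$ for $M_1=2e\cdot2^mM$. Hence
\[
\EE_g\|T_g\Psi_g\|_2^{2e}\leq\EE_{\uu\in Y}\int\big\|g\mapsto\Psi_g(\uu+\zz)\overline{\Psi_g(\uu)}\big\|_{M_1}\,d\nu_e(\zz),
\]
where $\nu_e$ is the law of an alternating sum of $2e$ independent samples from $\nu$.

We have $|Y|=q^{2e}$. By Lemma \ref{key}, the density of $\nu_e$ with respect to the uniform measure is at most
\[
\sum_\xi|\hat\nu(\xi)|^{2e}\leq1+q^{2e}\,O(1/q)^{2e}=O(1).
\]
At the cost of a constant factor, we may thus take $\uu$ and $\uu+\zz$ to be independent and uniform. Fix all their coordinates except the coordinate $u_0$ of $\uu$, and apply \eqref{vdc} with $t=u_0$. This yields
\[
\Big(\EE_g\|T_g\Psi_g\|_2^{2e}\Big)^2\ll\EE_{v,v'\in V}\big\|\Phi(\cdot\,;v)\overline{\Phi(\cdot\,;v')}\big\|_{2M_1}.
\]
The average of the right side over $\hh$ is $I_{s-1}(2M_1)$. The lemma now follows from \eqref{eta} and H\"older's inequality.
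\end{proof}

\begin{proof}[Proof of Lemma \ref{slopes}]
Let $\Phi$ be a product of $m\geq1$ translates of $K$ and $\overline K$. For fixed $y$, the function $\Phi(\cdot,y)$ is an $m$-fold product whose shifts do not depend on $y$. Proposition \ref{lowering} gives, for every $s$,
\begin{equation}\label{axis}
\|\Phi\|_{U^s(W_1)}^{2^s}\leq\|\Phi\|_{W_1}^2+O(q^{-c}),
\end{equation}
and likewise for $W_2$.

Next let $H=\{(h,\beta h):h\in W\}$ with $\beta\neq0$. We claim that
\begin{equation}\label{slant}
\|\Phi\|_H\ll\|\Phi\|_{W_1}^c+q^{-c}.
\end{equation}
Write $\EE(\Phi|H)(x,y)=u(y-\beta x)$, so that $\|\Phi\|_H^2=\EE_{x,y}\Phi(x,y)\overline{u(y-\beta x)}$. Lemma \ref{key}, applied in $x$ for each $y$, gives
\[
\|\Phi\|_H^{2^{m+1}}\leq\operatorname{Re}\EE_y\int\prod_\epsilon\C^{|\epsilon|+1}u(y-\beta z_\epsilon)\,d\nu(\zz)+O(1/q).
\]
Fix $(\lambda,\mu)\in\Omega$ in \eqref{nu}. What remains is an average over $y,v\in W$ of translates of $u$ and $\overline u$, evaluated at the forms $y-\beta v/\lambda_\epsilon$. The $\lambda_\epsilon$ are distinct, so Lemma \ref{gvn} bounds this average by $\|u\|_{U^s}$ with $s=2^m-1$. Since $\EE(\Phi|H)$ is an average of translates of $\Phi$, the triangle inequality gives
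\[
\|u\|_{U^s}=\|\EE(\Phi|H)\|_{U^s(W_1)}\leq\|\Phi\|_{U^s(W_1)}.
\]
Now \eqref{axis} implies \eqref{slant}.

Every iterated difference of $K$ is a function $\Phi$ of the above kind. By \eqref{recursion}, \eqref{slant} and H\"older's inequality, we can replace the subgroups $H_j$ with $\alpha_j\beta_j\neq0$ by $W_1$, one at a time and with polynomial loss. In the same way, \eqref{axis} lets us delete repetitions of $W_1$ and of $W_2$. If one of these two subgroups is missing at the end, we append it.
\end{proof}

\section{Counting the configurations}

We now assemble the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $k$, starting from the trivial case $k=0$. Split each $f_i$ into its mean and a function of mean zero. The induction hypothesis handles all terms in which some function is constant. After rescaling, we may therefore assume that every $f_i$ has mean zero.

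By the induction hypothesis again, the mean of the dual function \eqref{dual} is $\prod_{i\neq j}\overline{\EE f_i}+O(q^{-c})$. So all the means remain $O(q^{-c})$ after any bounded number of replacements. In particular, the function $f_0'$ of Corollary \ref{control} has mean $O(q^{-c})$. It is right-invariant under $B\leq P_0$, so Corollary \ref{root lowering} gives $\|f_0'\|_{U^s(Z)}\ll q^{-c}$. Corollary \ref{control} then shows that $|\Lambda(f_0,\dots,f_k)|\ll q^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
Let $A$ have density $\alpha$, and put $c_0=2^{-2^k}$. By Theorem \ref{count}, the proportion of $g$ with $ga_0,\dots,ga_k\in A$ is $\alpha^{k+1}+O_k(q^{-c_0})$. This is positive once $\alpha$ exceeds a large multiple of $q^{-c_0/(k+1)}$. Since $|\PP^n(\FF)|\leq2q^n$, the theorem holds with $c=c_0/(k+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{counting lemma}]
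Let $\eta>0$ be small. Call $\kappa'$ a \emph{step function} if it takes values in $[0,1]$ and is constant on products of cells, for some partitions of the points and of the lines into $O_\eta(1)$ cells. Expand $\kappa'$ over the cells, and apply Theorem \ref{main} on each coset of $\SL_3(\FF)$ to the stabilisers of the vertices of $J$. These are distinct maximal parabolic subgroups, so
\begin{equation}\label{step}
\EE_g\prod_{\tau\in E(J)}\kappa'(g\tau)=t(J,\kappa')+O_\eta(q^{-c}).
\end{equation}
The same argument for a single flag shows that, for $1$-bounded $u$ and $w$, the averages of $\kappa'(p,\ell)u(p)w(\ell)$ over $\Fl$ and over all pairs differ by $O_\eta(q^{-c})$. Replacing $1_\Ed$ by $\kappa'$ one edge at a time, we deduce from Theorem \ref{flags} and \eqref{step} that
\begin{equation}\label{compare}
|\rho-t(J,\kappa')|\ll\|1_\Ed-\kappa'\|_\square^c+O_\eta(q^{-c}).
\end{equation}

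Let $\kappa$ be a $\delta$-model of $\Ed$. The weak regularity lemma \cite{FrK} provides a step function $\kappa'$ within $\eta$ of $\kappa$ in the usual cut norm for dense graphs. Then
\[
|t(J,\kappa)-t(J,\kappa')|\ll\eta\qquad\text{and}\qquad\|1_\Ed-\kappa'\|_\square\ll\delta+\eta+O_\eta(q^{-c}).
\]
The first assertion follows from \eqref{compare} on taking $\eta$ and $\delta$ small, and then $q$ large.

For the second assertion, run the energy increment proof of the weak regularity lemma on the probability space $\Fl$. It gives a step function $\kappa'$ with $\|1_\Ed-\kappa'\|_\square\leq\eta$ whose mean on $\Fl$ is $|\Ed|/|\Fl|$. By H\"older's inequality, $t(J,\kappa')\geq t(K_{k,k},\kappa')\geq(\EE_{p,\ell}\kappa')^{k^2}$. Apply \eqref{compare} once more.
\end{proof}

\begin{proof}[Proof of Corollary \ref{de finetti}]
Let $A$ be the random set, and let $a_0,\dots,a_k$ be distinct points. Take a finite subfield $\FF_q\subset K$ over which they are defined, and let $\alpha_q$ be the density of $A$ in $\PP^n(\FF_q)$. By invariance and Theorem \ref{count}, the probability that $A$ contains $a_0,\dots,a_k$ equals the expectation of $\alpha_q^{k+1}$, up to $O_k(q^{-c})$.

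Letting $q\to\infty$, we see that this probability depends only on $k$. By inclusion--exclusion, the variables $1_A(a)$ are exchangeable, and the classical theorem of de Finetti applies.
\end{proof}

\end{document}
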